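\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\EE{\mathbb E}
\def\cA{\mathcal A}\def\cG{\mathcal G}\def\cK{\mathcal K}
\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cS{\mathcal S}
\def\fH{\mathfrak H}\def\eps{\varepsilon}
\def\la{\langle}\def\ra{\rangle}
\def\Op{\operatorname{Op}}\def\tr{\operatorname{tr}}\def\Tr{\operatorname{Tr}}
\def\Av{\operatorname{Av}}\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\title[The linear Boltzmann equation in a perfect crystal]{The linear Boltzmann equation for a quantum particle in a perfect crystal: decoherence by a weak static field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a quantum particle in a periodic array of small scatterers obeys the linear Boltzmann equation in the Boltzmann-Grad limit, once it is exposed to a generic static potential that varies on the scale of the mean free path. This potential is too weak to appear in the limit equation. It only has to change the phase of the wave function by a large amount during one free flight. The result holds in dimension $d\geq3$, for all times and all coupling constants, with the full quantum cross section, and for every uniformly discrete scatterer configuration with a density. Previous derivations for deterministic scatterers required a damping term. The proof combines a trace norm estimate for a short time step with the observation that the field records the occupation measure of the particle's path.
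\end{abstract}

\maketitle

\section{Introduction}

In 1905 Lorentz \cite{Lorentz} proposed to describe the motion of electrons through a metal by the linear Boltzmann equation. Its derivation from the Schr\"odinger equation in the limit of low scatterer density is due to Eng and Erd\H os \cite{EE}, see also \cite{Mik}, and assumes that the scatterers are placed at random. In a crystal they are not. For classical particles in a periodic array the Boltzmann equation fails \cite{Golse}, and a different process takes its place \cite{CG,MS}.

The quantum problem for a periodic array was studied by Griffin and Marklof \cite{GM1}. They proved convergence up to second order in the coupling constant, and conjectured that the full limit exists and violates the Boltzmann equation. In \cite{GM2} they computed this limit for small coupling, assuming a hypothesis of Berry-Tabor type. The Boltzmann equation has been recovered by Castella \cite{Castella} in the periodic setting, and by Griffin \cite{Griffin} for general configurations, but only after adding a damping term which destroys the unitarity of the evolution. For the weak-coupling limit in a periodic potential see \cite{GS}.

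In this paper we derive the linear Boltzmann equation for a perfect crystal from a unitary evolution with a time-independent Hamiltonian. The only addition to the model of \cite{GM1} is a smooth macroscopic potential whose amplitude tends to zero.

Let $d\geq3$. Let $\cP\subset\RR^d$ be uniformly discrete with density $\rho$, that is,
\begin{equation}\label{dens}
\lim_{R\to\infty}R^{-d}\sum_{q\in\cP}f(q/R)=\rho\int_{\RR^d} f\qquad(f\in C_c(\RR^d)).
\end{equation}
The main example is $\cP=\ZZ^d$. All periodic point sets and all regular cut-and-project quasicrystals are also covered. Given a real single-site potential $W\in\cS(\RR^d)$ and a real external potential $\Phi$, consider
\begin{equation}\label{H}
H=-\frac{h^2}2\Delta+\sum_{q\in\cP}W\big(r^{-1}(x-q)\big)+\Phi(r^{d-1}x),\qquad h=r .
\end{equation}
The coupling constant is included in $W$ and is arbitrary. The mean free path is of order $r^{1-d}$, and we measure length and time in this unit. Thus we set
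\[
U(t)=e^{-itr^{1-d}H/h},\qquad \Op(a)=a^{\rm Weyl}(r^{d-1}x,-ih\nabla),\qquad \tr=(2\pi r^d)^d\Tr .
\]
Then $\tr[\Op(a)\Op(b)]=\int ab$ for $a,b\in L^2(\RR^{2d})$. Up to factors of $2\pi$, this is the scaling of \cite{GM1}.

The linear Boltzmann equation for a density $f(t,X,p)$ reads
\begin{equation}\label{LB}
\partial_tf+p\cdot\nabla_Xf=\int_{\RR^d}\big[\Sigma(p',p)f(t,X,p')-\Sigma(p,p')f(t,X,p)\big]\,dp',
\end{equation}
with collision kernel
\[
\Sigma(p,p')=(2\pi)^{d+1}\rho\,|T(p',p)|^2\,\delta\big(\tfrac12|p|^2-\tfrac12|p'|^2\big).
\]
Here $T(p',p)$ is the kernel, with respect to the unitary Fourier transform, of the $T$-operator $W-W(-\frac12\Delta+W-E-i0)^{-1}W$ at $E=\frac12|p|^2$. We write $L(t)a$ for the solution with initial data $a$. By unitarity of the scattering matrix, $L(t)$ is a contraction of $L^2(\RR^{2d})$.

To say what a generic field is, fix real functions $\phi_1,\phi_2,\ldots\in C_c^\infty(\RR^d)$ whose span is dense in $C_0(\RR^d)$, scaled so that $\sum_k\|\phi_k\|_{C^m}<\infty$ for every $m$. Let $\xi_1,\xi_2,\ldots$ be independent random variables with absolutely continuous distributions on $[-1,1]$. Our main result is the following.

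\begin{thm}\label{main}
Let $\Phi=\delta_r\sum_k\xi_k\phi_k$, where $\delta_r\to0$ and $r^{-d}\delta_r\to\infty$ as $r\to0$. Then, for all $t>0$ and $a,b\in L^2(\RR^{2d})$,
\begin{equation}\label{limit}
\lim_{r\to0}\tr\big[U(t)\Op(a)U(t)^{-1}\Op(b)\big]=\int_{\RR^{2d}}(L(t)a)\,b
\end{equation}
in probability.
\end{thm}

The field is static and smooth on the macroscopic scale. It therefore provides neither the microscopic disorder of \cite{EE} nor the rapid decorrelation in time used in \cite{PV}.

The amplitude $r^d$ is the threshold below which the field has no effect, since switching off $\Phi$ changes $U(t)$ by at most $tr^{-d}\|\Phi\|_\infty$ in norm. We do not settle the conjecture of \cite{GM1}, which concerns $\Phi=0$. If it holds, then the threshold in Theorem \ref{main} is optimal, and the process found in \cite{GM2} is destroyed by a generic weak field above that threshold.

We will in fact prove a more general statement. Denote by $C_b^\infty$ the smooth functions that are bounded together with all derivatives.

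\begin{thm}\label{general}
Let $\Phi=\Phi_r$ be a real random element of $C_b^\infty(\RR^d)$. Assume that, as $r\to0$,
\begin{enumerate}
\item[(i)] the essential supremum of $\|\Phi_r\|_{C^m}$ tends to zero for every $m$;
\item[(ii)] for every $k$ and every $\lambda\in\RR$, the total variation distance between the laws of $\Phi_r$ and $\Phi_r+r^d\lambda\phi_k$ tends to zero.
\end{enumerate}
Then \eqref{limit} holds in probability for all $t>0$ and $a,b\in L^2(\RR^{2d})$.
\end{thm}

Theorem \ref{main} follows, because translation is continuous in $L^1(\RR)$.

The proof has two parts. We first show that a short macroscopic time step reproduces the Boltzmann generator, provided that the coherence between different momenta is discarded before the step. We then show that discarding it costs nothing. By (ii), the Fourier variable dual to $\Phi$ is an observable of the limit system, and it equals the occupation measure of the path. A path without self-intersections can be read off from its occupation measure and its endpoint, so it interferes with no other path. In dimension $d\geq3$ these paths carry all the probability.

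The idea that an environment records paths goes back to Feynman and Vernon \cite{FV}. Smooth perturbations with infinitely many parameters were used by Sinai \cite{Sinai} in a lattice point problem. The strategy of following only paths without recollisions, and then appealing to conservation of mass, is that of Gallavotti \cite{Gal} for the classical Lorentz gas.

The paper is organised as follows. Section \ref{sec:weyl} fixes notation and Section \ref{sec:free} estimates the propagation between scatterers. Sections \ref{sec:duhamel} and \ref{sec:kernel} treat a single time step. The limit system is constructed in Section \ref{sec:occ}, its paths are analysed in Section \ref{sec:hist}, and Section \ref{sec:proof} completes the proof of Theorem \ref{general}.

\section{Microscopic units and Weyl calculus}\label{sec:weyl}

From now on we measure length in units of $r$, and put
\[
\eps=r^d,\qquad Q=r^{-1}\cP,\qquad X=\eps x,\qquad p=-i\nabla,\qquad f_q=f(\,\cdot-q).
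\]
Then $\Op(a)=a^{\rm Weyl}(X,p)$ and $U(t)=e^{-itH/\eps}$, where
\[
H=H_0+V,\qquad H_0=\tfrac12p^2+\Phi(X),\qquad V=\sum_{q\in Q}W_q .
\]
Set $U_0(t)=e^{-itH_0/\eps}$ and $\la p\ra=(1+p^2)^{1/2}$. By \eqref{dens}, the measures $\eps^{d-1}\sum_q\delta_{\eps q}$ converge vaguely to $\rho\,dX$.

We write $\|A\|$ for the operator norm and $\|A\|_m=(\tr|A|^m)^{1/m}$ for the Schatten norms formed with $\tr=(2\pi\eps)^d\Tr$. These satisfy H\"older's inequality. All estimates in Sections \ref{sec:weyl}--\ref{sec:kernel} are deterministic. They use only assumption (i) and are uniform in $\Phi$. The notation $A=O_m(\kappa)$ means that $\limsup_{r\to0}\sup_\Phi\|A\|_m\ll\kappa$.

We use the standard semiclassical calculus \cite{Zworski}. For $a,b\in C_b^\infty$ we have $\Op(a)\Op(b)=\Op(ab)+O(\eps)$ and $\|\Op(a)\|\leq\|a\|_\infty+o(1)$. By (i) we also have $\eps^{-1}[\Phi(X),\Op(a)]=o(1)$. Hence, in norm and locally uniformly in $t$,
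\begin{equation}\label{egorov}
U_0(-t)\Op(a)U_0(t)=\Op\big(a(X+tp,p)\big)+o(1).
\end{equation}
For $a\in C_c^\infty$, $f\in\cS$ and $|s|\leq\tau/\eps$ this gives, in $L^2$,
\begin{equation}\label{freeze}
\Op(a)e^{isH_0}f_q=e^{isH_0}\big(a(\eps q,p)f\big)_q+O(\tau)+o(1).
\end{equation}
Since $V+\Phi(X)$ is bounded in $C_b^\infty$, the graph norm of $H^k$ is uniformly equivalent to a Sobolev norm. Therefore
\begin{equation}\label{sob}
\sup_t\|\la p\ra^{2k}U(t)\la p\ra^{-2k}\|\ll_k1,
\end{equation}
and likewise for $U_0$.

We make two reductions. Both sides of \eqref{limit} are bounded bilinear forms on $L^2$. We may thus assume that $b\in C_c^\infty$ is real and that $a=a_0^2$, where $a_0$ is real and smooth, $\int a_0^2=1$, and $a_0$ is supported in
\[
\{|X|\leq R_0,\ v_-\leq|p|\leq v_+\},\qquad v_->0 .
\]
We may also replace $\Op(a)$ by $\Op(a_0)^2$.

Secondly, we may remove all scatterers with $|\eps q|>L$. Indeed, let $\tilde U$ be the resulting evolution, and let $\psi$ be a cutoff equal to $1$ near $0$ and supported in the ball of radius $\frac12$. The removed potential is $O(r^\infty)$ on the support of $\psi(X/L)$. So Duhamel's formula and \eqref{sob} give
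\[
\big(\psi(X/L)U(t)-\tilde U(t)\psi(X/L)\big)\Op(a_0)=O_2(1/L).
\]
It therefore suffices to prove \eqref{limit} for every large fixed $L$. From now on $\#Q\ll\eps^{1-d}$. We fix $t$, and a real $\chi\in C_c^\infty(\{|X|<L,\,p\neq0\})$ which equals $1$ on the set $\{|X|\leq R_0+v_+(t+2),\ v_-\leq|p|\leq v_+\}$.

\section{Propagation between scatterers}\label{sec:free}

We need Fujiwara's description of the propagator \cite{Fujiwara}. If $\Phi$ ranges over a bounded subset of $C_b^\infty$, there is $\tau_0\in(0,1]$ such that for $0<|u|\leq\tau_0$ the kernel of $U_0(u)$ in the variable $X$ is
\[
(2\pi i\eps u)^{-d/2}A(u,X,X')\,e^{iS(u,X,X')/\eps}.
\]
Here $S$ is the classical action. The function $A-1$ and all its $(X,X')$-derivatives are $O(u)$, uniformly in $\eps\leq1$. The same bound holds for the derivatives of $S-|X-X'|^2/2u$ of order at least two. It holds for the first derivatives as well, since the force is bounded.

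\begin{lem}\label{lem:disp}
Let $f,g$ lie in a bounded subset of $\cS$, let $y,y'\in\RR^d$, and let $|s|\leq\tau/\eps$ with $\tau\leq\tau_0$. For every $N$,
\begin{equation}\label{disp1}
|\la f_y,e^{-isH_0}g_{y'}\ra|^2\ll\la s\ra^{-d}\big\la (y-y')/\la s\ra\big\ra^{-N}.
\end{equation}
If $|s|\geq1$ and $v=(y-y')/s$, then
\begin{equation}\label{disp2}
|\la f_y,e^{-isH_0}g_{y'}\ra|^2=\Big(\frac{2\pi}{|s|}\Big)^d\Big(|\hat f(v)\hat g(v)|^2+O\big((\tau+|s|^{-1})\la v\ra^{-N}\big)\Big).
\end{equation}
\end{lem}

\begin{proof}
For $|s|\leq1$ the function $e^{-isH_0}g_{y'}$, translated back by $y'$, stays in a bounded subset of $\cS$. This gives \eqref{disp1} in that range.

For $|s|\geq1$ insert Fujiwara's kernel at $u=\eps s$, $X=\eps(y+x)$, $X'=\eps(y'+x')$. The phase $S/\eps$ is a constant plus $p_1\cdot x-p_0\cdot x'+\varrho(x,x')$, where $p_0,p_1=v+O(\tau)$. The remainder $\varrho$ vanishes to second order at $0$, and its derivatives of order at least two are $O(1/|s|)$. Hence
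\[
Ae^{i\varrho}\,\overline{f(x)}g(x')=\overline{f(x)}g(x')+O(\tau+|s|^{-1})
\]
in every Schwartz seminorm. Integrating against $e^{i(p_1\cdot x-p_0\cdot x')}$ gives \eqref{disp2}, and hence \eqref{disp1}.
\end{proof}

The points of $Q$ are at distance $\gg1/r$ from each other. For $N>d$ it follows that
\begin{equation}\label{sum}
\sum_{q'\in Q\setminus\{q\}}\la s\ra^{-d}\big\la(q-q')/\la s\ra\big\ra^{-N}\ll\eps\qquad(s\in\RR,\ q\in Q).
\end{equation}

\section{Duhamel's principle}\label{sec:duhamel}

For a time interval $I=[u,u']$ let
\[
C_I=U_0(-u')U(u'-u)U_0(u)-1,\qquad C=C_{[0,\tau]} .
\]
If $[0,\tau]$ is divided into intervals $I$, then $1+C$ is the time-ordered product of the unitary operators $1+C_I$.

Write $W=\zeta w\zeta$, with $\zeta\in\cS$ positive and $w$ real and bounded. (For $\zeta$ one can take a Gaussian convolved with a rapidly decreasing local majorant of $|W|^{1/2}$.) Put $\Lambda=\la p\ra^{-2d}$. The operator $\zeta\Lambda$ is of trace class \cite[Theorem 4.5]{Simon}. Let $w'$ be any bounded operator with $\Im w'\leq0$, and mark with a prime the objects obtained on replacing $W$ by $\zeta w'\zeta$. Then $U'(u)$ is a contraction for $u\geq0$.

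\begin{lem}\label{lem:duh}
We have $\|(C_I'-C_I)\Lambda\|_1\ll|I|\,\Tr|(w'-w)\zeta\Lambda|$. In particular, taking $w'=0$,
\begin{equation}\label{apriori}
\|C_I\Lambda\|_2^2\leq2\|C_I\Lambda\|_1\ll|I| .
\end{equation}
\end{lem}

\begin{proof}
Use $U'(u)-U(u)=-i\eps^{-1}\int_0^uU'(u-s)(V'-V)U(s)\,ds$ together with \eqref{sob}, and note that $\eps^{d-1}\#Q\ll1$.
\end{proof}

This allows us to replace $W$ by a slightly absorbing scatterer of finite rank. Let $P_n$ be the projection onto the first $n$ Hermite functions $h_1,\ldots,h_n$, and take
\[
w'=P_n(w-i/n)P_n,\qquad f^k=\zeta h_k .
\]
As $n\to\infty$ we have $w'\to w$ strongly, and so $\Tr|(w'-w)\zeta\Lambda|\to0$.

The corresponding $T$-operators are
\[
T'=\zeta(1+w'R_E)^{-1}w'\zeta,\qquad R_E=\zeta(\tfrac12p^2-E-i0)^{-1}\zeta .
\]
For $E>0$ the operator $R_E$ is compact and norm continuous in $E$, and $1+wR_E$ is invertible. This is the limiting absorption principle combined with the absence of positive eigenvalues \cite{Agmon}, \cite[XIII.8, XIII.13]{RS}. Hence $T(p',p)$ is continuous, and
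\begin{equation}\label{Tconv}
T'(p',p)\to T(p',p)\quad(n\to\infty),\qquad\text{locally uniformly on }|p|=|p'|>0 .
\end{equation}

For the rest of this section $n$ is fixed and $w'$ is viewed as an $n\times n$ matrix. Implied constants may depend on $n$ but not on $\tau$. Define
\[
J:L^2(\RR^d)\to L^2([0,\tau/\eps]\times Q;\mathbb C^n),\qquad (J\psi)_k(s,q)=\la f^k_q,e^{-isH_0}\psi\ra .
\]
The kernel of $JJ^*$ is $\la f^k_q,e^{-i(s-s')H_0}f^l_{q'}\ra$. Let $G$ be its part with $s>s'$, so that $G+G^*=JJ^*$.

Let $u$ be defined like $J\psi$ with $H'$ in place of $H_0$. Duhamel's formula says that $u=J\psi-iGw'u$ and $C'\psi=-iJ^*w'u$. Hence
\begin{equation}\label{BS}
C'=-J^*\Theta J,\qquad\Theta=\big((iw')^{-1}+G\big)^{-1}.
\end{equation}
Because of the absorption, $\Re(iw')^{-1}$ is positive definite. As $\Re G\geq0$, we obtain $\|\Theta\|\ll1$, whatever resonances the configuration may have.

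By \eqref{disp1} and \eqref{sum}, the part of $JJ^*$ with $q=q'$ is $O_2(\tau^{1/2})$, and the part with $q\neq q'$ is $O_2(\tau)$. Also $J=O_2(\tau^{1/2})$. H\"older's inequality gives
\begin{equation}\label{holder}
J^*ZJ=O_1(\tau^{3/2})\qquad\text{whenever } Z=O_2(\tau).
\end{equation}

\begin{lem}\label{lem:double}
If $I,I'\subset[0,\tau]$ are non-overlapping intervals, then
\[
\limsup_{r\to0}\sup_\Phi\|C_{I'}C_I\Lambda\|_1=o(\tau)\qquad(\tau\to0).
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:duh} and \eqref{sob}, passing to $C'_{I'}C'_I$ costs an arbitrarily small multiple of $\tau$ if $n$ is large. Apply \eqref{BS} on each interval, with $J$ restricted to the corresponding times. The middle factor $J_{I'}J_I^*$ is $O_2(\tau)$, since its part with $q=q'$ has squared norm $\ll\eps\int|s|\la s\ra^{-d}ds\ll\eps$. Now use \eqref{holder}.
\end{proof}

For a bounded matrix function $m(X,E)$, let $[m]$ be the compression to $[0,\tau/\eps]$ of the Fourier multiplier in $s$ which acts at site $q$ as $m(\eps q,E)$ on $e^{-isE}$.

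\begin{lem}\label{lem:single}
Let $b\in C_c^\infty(\{|X|<L,\,p\ne0\})$ be real. Then
\[
C'^*\Op(b)C'=J^*[m]J+O_1(\tau^{3/2}),
\]
where $m$ is continuous, Hermitian, and compactly supported in $\{|X|<L,\,E>0\}$. Furthermore
\begin{equation}\label{km}
\sum_{k,l}\hat f^k(p)\,m_{kl}(X,\tfrac12|p|^2)\,\overline{\hat f^l(p)}=2\pi\int|T'(p',p)|^2\delta(\tfrac12|p|^2-\tfrac12|p'|^2)\,b(X,p')\,dp' .
\end{equation}
\end{lem}

\begin{proof}
Define $J_b$ like $J$, with $b(\eps q,p)f^k$ in place of $f^k$ at site $q$. By \eqref{freeze}, $\Op(b)J^*-J_b^*=O_2(\tau^{3/2})$. As $\|C'\|\leq2$, formula \eqref{BS} gives
\[
C'^*\Op(b)C'=J^*\Theta^*JJ_b^*\Theta J+O_1(\tau^2).
\]
The parts of $G$ and $JJ_b^*$ with $q\neq q'$ are $O_2(\tau)$. In the parts with $q=q'$ we may replace $H_0$ by $\frac12p^2$, by (i), \eqref{disp1} and dominated convergence. Thus $G=[g]+O_2(\tau)$ and $JJ_b^*=[\gamma]+O_2(\tau)$, with
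\begin{align*}
g_{kl}(E)&=-i\la f^k,(\tfrac12p^2-E-i0)^{-1}f^l\ra,\\
\gamma_{kl}(X,E)&=2\pi\la f^k,\delta(\tfrac12p^2-E)\,b(X,p)f^l\ra .
\end{align*}
These multipliers have convolution kernels of size $O(\la s\ra^{-d/2})$. So they are bounded and continuous, and their commutators with the indicator function of $[0,\tau/\eps]$ tend to zero in $\|\cdot\|_2$. The same then holds for $\theta=((iw')^{-1}+g)^{-1}$, which is bounded because $\Re g\geq0$.

It follows that $((iw')^{-1}+G)[\theta]=1+O_2(\tau)$, whence $\Theta=[\theta]+O_2(\tau)$. Consequently $\Theta^*JJ_b^*\Theta=[m]+O_2(\tau)$ with $m=\theta^*\gamma\theta$, and \eqref{holder} gives the first claim. Equation \eqref{km} follows from $T'(p',p)=-i\sum_{k,l}\hat f^k(p')\theta_{kl}\overline{\hat f^l(p)}$.
\end{proof}

\section{The collision kernel}\label{sec:kernel}

The operator $J^*[m]J$ is a sum over incoming spherical waves, and is not close to a classical observable. It becomes one after averaging over microscopic translations. Let
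\[
\Av Z=\frac1M\sum_{j=1}^Me^{-ijp_1}Ze^{ijp_1},\quad M=\lceil\tau^{-2}\rceil,\qquad \cK b(X,p)=\int\Sigma(p,p')b(X,p')\,dp' .
\]

\begin{prop}\label{prop:step}
Let $b$ be as in Lemma \ref{lem:single} and let $\eta>0$. There is a real $k\in C_c^\infty$ with $\|k-\cK b\|_\infty\leq\eta$ such that, for all small $\tau$,
\[
\limsup_{r\to0}\sup_\Phi\big\|\Op(\chi)\big(\Av(C^*\Op(b)C)-\tau\Op(k)\big)\Op(\chi)\big\|_1\leq\eta\tau .
\]
\end{prop}

\begin{proof}
The operator $\Lambda^{-1}\Op(\chi)$ is bounded, and $\Lambda$ commutes with translations. By Lemma \ref{lem:duh} and \eqref{Tconv} we may therefore fix a large $n$ and replace $C,T$ by $C',T'$. We then apply Lemma \ref{lem:single}.

Both $\tau^{-1}J^*[m]J$ (in $\|\cdot\|_1$) and the left side of \eqref{km} depend linearly and boundedly on $m$ in the supremum norm. By uniform approximation with finite sums, it is enough to treat
\[
m(X,E)=\beta(X)\psi(E)^2ee^*,
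\]
with $e\in\mathbb C^n$ and real $\beta,\psi\in C_c^\infty$, where $\beta$ is supported in $|X|<L$.

Put $\varphi=\psi(\frac12p^2)\sum_ke_kf^k\in\cS$. Applied to $s\mapsto\la f_q,e^{-isH_0}\,\cdot\,\ra$, the multiplier $\psi$ replaces $f_q$ by $\psi(H_0)f_q=(\psi(\frac12p^2)f)_q+o(1)$. The ends of the time interval contribute $o(1)$. Moreover $\|[e^{-ijp_1},e^{isH_0}]\|\leq j\tau\|\nabla\Phi\|_\infty=o(1)$. Hence, up to $o(1)$ in $\|\cdot\|_1$, the operator $\Av(J^*[m]J)$ equals
\[
Y=\frac1M\sum_{j=1}^M\sum_{q\in Q}\beta(\eps q)\int_0^{\tau/\eps}|e^{isH_0}\varphi_{q+j\mathbf e}\ra\la e^{isH_0}\varphi_{q+j\mathbf e}|\,ds,
\]
where $\mathbf e=(1,0,\ldots,0)$. In view of \eqref{km} and $\|\Op(\chi)\|_2\ll1$, it remains to prove that
\begin{equation}\label{var}
Y-\tau\Op(k)=O_2(\tau^{3/2}),\qquad k(X,p)=(2\pi)^d\rho\,\beta(X)|\hat\varphi(p)|^2 .
\end{equation}

By \eqref{freeze} and \eqref{dens}, we have $\tr[Y\Op(k)]=\tau\int k^2+O(\tau^2)+o(1)$. Next expand $\tr Y^2$ as a sum over $j,j',q,q'$. By \eqref{disp1}, the terms with $q=q'$ contribute
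\[
\ll\tau M^{-2}\sum_{j,j'}\la j-j'\ra^{1-d}\ll\tau^3 .
\]
Among the terms with $q\neq q'$, the range $|s-s'|\leq\delta/\eps$ contributes $O(\tau\delta)$, by \eqref{sum}. In the remaining range we use \eqref{disp2} and \eqref{dens}. Letting $r\to0$ and then $\delta\to0$, we obtain, up to $O(\tau^3)$,
\[
(2\pi)^{2d}\rho^2\int_0^\tau\!\!\int_0^\tau\!\!\iint\frac{\beta(X)\beta(X')}{|u-u'|^d}\Big|\hat\varphi\Big(\frac{X-X'}{u-u'}\Big)\Big|^4dX\,dX'\,du\,du' .
\]
This equals $\tau^2\int k^2+O(\tau^3)$. Expanding the square now proves \eqref{var}.
\end{proof}

\section{Occupation measures}\label{sec:occ}

We now use assumption (ii). To control the variance in \eqref{limit}, we consider two non-interacting particles $l=1,2$ in the same field. Superscripts indicate the tensor factor on which an operator acts, and each factor carries the trace $\tr$.

For $\phi$ in the real span of the $\phi_k$, let $U_\phi$ and $U_{0,\phi}$ be the evolutions with $\Phi$ replaced by $\Phi+\eps\phi$. A {\em word} is a family, indexed by $r$ and $\Phi$, obtained from
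\[
\Psi_0=\Op(a_0)\otimes\Op(a_0)
\]
by finitely many left multiplications with operators $U^l_\phi(u)$, $U^l_{0,\phi}(u)$ and $\Op^l(a)$, where $u\in\RR$ and $a\in C_b^\infty$. Fix a sequence $r\to0$ and a free ultrafilter. On the span of the words define
\[
\la\Psi,\Psi'\ra=\lim\ \mathbf E\tr(\Psi^*\Psi'),
\]
where $\mathbf E$ is the expectation over $\Phi$ and the limit is along the ultrafilter. Let $\fH$ be the Hilbert space obtained by dividing out null vectors and completing. The above left multiplications act on $\fH$.

By the symbol calculus, the $\Op^l(a)$ represent a commutative algebra. By \eqref{sob} and $\eps^{-1}[H,X]=-ip$, every word satisfies
\begin{equation}\label{tight}
\|\la p^l\ra^k\Psi\|+\|\la p^l\ra^k\Psi\|_2+\|\,|X^l|\Psi\|_2\ll1 .
\end{equation}
So no mass escapes to infinity, and $\Op^l(a)$ acts on $\fH$ as the function $a(z^l)$ of commuting self-adjoint operators $z^l=(X^l,p^l)$.

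Let $\alpha_\phi$ be the substitution $\Phi\mapsto\Phi+\eps\phi$. It maps words to words, and by (ii) it is unitary on $\fH$. It commutes with $z^1,z^2$, fixes $\Psi_0$, and satisfies $\alpha_\phi U^l=U^l_\phi\alpha_\phi$. Since $\|U_\phi(u)-U(u)\|\leq|u|\,\|\phi\|_\infty$, the groups $\lambda\mapsto\alpha_{\lambda\phi_k}$ are strongly continuous. Write $\alpha_{\lambda\phi_k}=e^{-i\lambda\mu_k}$.

We thus have a joint spectral measure on the space of {\em states}
\[
\omega=(\mu,z^1,z^2)\in\RR^{\mathbb N}\times\RR^{2d}\times\RR^{2d}.
\]
We identify bounded Borel functions of $\omega$ with operators on $\fH$, and call the spectral measure of a vector its {\em law}. The law of $\Psi_0$ has $\mu=0$, with $z^1,z^2$ independent of density $a_0^2$. A finite measure on $\RR^d$ is identified with the sequence of its integrals against the $\phi_k$, which determines it.

The speeds $|p^l|$ are conserved. Indeed $\|V\Lambda\|_2^2\ll\eps$, so that $\|(H^l-\frac12(p^l)^2)\Psi\|_2\to0$ for every word, by \eqref{tight}. The resolvents of $H^l$ and $\frac12(p^l)^2$ therefore agree on $\fH$, and so $|p^l|$ commutes with $U^l$. We restrict $\fH$ to the subspace where $v_-\leq|p^1|,|p^2|\leq v_+$.

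A {\em move} of particle $l$ of duration $u$ is given by a $|p^l|$-Lipschitz curve $\gamma:[0,u]\to\RR^d$ starting at $X^l$. It replaces $X^l$ by $\gamma(u)$, adds the occupation measure $\int_0^u\delta_{\gamma(s)}ds$ to $\mu$, and replaces $p^l$ by any vector of the same length. The move is {\em free} if $\gamma(s)=X^l+sp^l$ and $p^l$ is unchanged. We omit the index $l$ of the moving particle when no confusion can arise.

\begin{lem}\label{lem:move}
The operator $U_0(u)$ transports the spectral measure by the free move. If $\Psi$ is carried by a set $A$ of states and $u\geq0$, then $U(u)\Psi$ is carried by the states reached from $A$ by moves of duration $u$. Its law is weakly continuous in $u$.
\end{lem}

\begin{proof}
By \eqref{egorov} and Duhamel's formula, $U_0(-u)U_{0,\phi}(u)$ acts on $\fH$ as multiplication by $\exp(-i\int_0^u\phi(X+sp)\,ds)$. Together with \eqref{egorov} this proves the first claim. By \eqref{apriori} and \eqref{tight}, $\|(U(u)-U_0(u))\Psi\|_2\ll|u|^{1/2}$ for every word, uniformly in $r$. This gives the continuity.

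For $\xi\in\RR^d$ we have the exact identity
\[
\frac d{du}U(-u)e^{i\xi\cdot X}U_\phi(u)=iU(-u)e^{i\xi\cdot X}\big(\xi\cdot p+\tfrac12\eps|\xi|^2-\phi(X)\big)U_\phi(u).
\]
By the bounds just used, the matrix elements of the right side between words are equicontinuous in $u$ as $r\to0$. The identity therefore passes to the limit. For $F=e^{i\xi\cdot X}\alpha_\phi$ it reads, weakly on $\fH$,
\begin{equation}\label{heis}
\frac d{du}U(-u)FU(u)=iU(-u)\big(\xi\cdot p-\phi(X)\big)FU(u).
\end{equation}

Consider the law under $U(u)\Psi$ of $(\mu_1,\ldots,\mu_k,X)$ and the conserved variables, namely $|p|$ and the coordinates of the other particle. By \eqref{heis} it solves a continuity equation with velocities $\dot\mu_i=\phi_i(X)$ and $\dot X=\bar p$. Here $\bar p$ is the conditional mean of $p$, so that $|\bar p|\leq|p|$. By the superposition principle \cite[Theorem 8.2.1]{AGS}, a weakly continuous family of probability measures solving a continuity equation with a bounded Borel velocity field consists of the time marginals of a measure on integral curves.

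Thus the support claim holds for the first $k$ coordinates of $\mu$. If $A$ is compact, so is the set of reached states, and we may let $k\to\infty$. The general case follows from inner regularity.
\end{proof}

Let $g$ range over the abelian group generated by the $\alpha_\phi$ and the $e^{i\xi\cdot z^l}$, $\xi\in\RR^{2d}$. For a bounded operator $Z$ on $\fH$, let $\EE Z$ be the weak average of $g^*Zg$ with respect to a fixed invariant mean. The map $\EE$ is positive, $\EE\circ\Av=\EE$, and $\EE Z$ commutes with all functions of the state. If $F,F'$ commute with all such functions, then $\EE(FZF')=F(\EE Z)F'$.

Let $\Psi=U^1(t_1)U^2(t_2)\Psi_0$ with $0\leq t_1,t_2\leq t$, and let $\nu$ be its law. For a real Borel function $F$ of the state put
\[
\la Z\ra_F=\la\Psi,F(\EE Z)\Psi\ra .
\]
The generator dual to \eqref{LB} is $\cA b=p\cdot\nabla_Xb+\cK b-b\,\cK1$.

\begin{lem}\label{lem:gen}
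The following hold uniformly in $t_1,t_2$ and $|F|\leq1$. If $Z$ is a self-adjoint element of the algebra generated by the left multiplications of one particle, then
\begin{equation}\label{dom}
|\la Z\ra_F|\ll\limsup_{r\to0}\sup_\Phi\|\Op(\chi)Z\Op(\chi)\|_1 .
\end{equation}
If $b$ is a real function of that particle which is smooth for $p\neq0$ and bounded with its derivatives on $\{v_-\leq|p|\leq v_+\}$, then as $\tau\to0$
\begin{align}
\la C^*bC\ra_F&=\tau\int F\,\cK b\,d\nu+o(\tau),\label{gain}\\
\la U(\tau)^*bU(\tau)\ra_F&=\int F\,(b+\tau\cA b)\,d\nu+o(\tau).\label{gen}
\end{align}
\end{lem}

\begin{proof}
By Lemma \ref{lem:move} the vectors $g\Psi$ and $Cg\Psi$ are carried by $\{\chi=1\}$. We may thus replace $Z$ by $Z'=\Op(\chi)Z\Op(\chi)$, and $b$ by $\chi b$.

From $\pm Z'\leq|Z'|$ we get $|\la Z'\ra_F|\leq\la|Z'|\ra_1$. Each $g\Psi$ is a tensor product of two operators of the form (unitary)$\,\cdot\Op(a_0)$. Its expectation of $|Z'|$ is therefore $\ll\|Z'\|_1$. This proves \eqref{dom}, and Proposition \ref{prop:step} then gives \eqref{gain}.

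Put $b_\tau(X,p)=b(X+\tau p,p)$, so that $U(\tau)^*bU(\tau)=(1+C)^*b_\tau(1+C)$. Unitarity gives $C+C^*=-C^*C$. Hence
\[
\EE\big(U(\tau)^*bU(\tau)\big)=b_\tau+\EE(C^*b_\tau C)-b_\tau\EE(C^*C).
\]
Replacing $b_\tau$ by $b$ in the last two terms costs $O(\tau)\la C^*C\ra_1=O(\tau^2)$. So \eqref{gen} follows from \eqref{gain}.
\end{proof}

\section{Regular histories}\label{sec:hist}

It remains to show that the average $\EE$ may be inserted before every time step. Let $\tau=t/N$. We perform $2N$ steps of duration $\tau$, moving particle 1 in the first $N$ and particle 2 in the last $N$. Let $\Psi_j$ be the vector after $j$ steps, so that $\Psi_{2N}=U^1(t)U^2(t)\Psi_0$. We abbreviate $U=U(\tau)$ and $U_0=U_0(\tau)$.

Fix $\eta\in(0,\frac14)$ and put $M_0=2\lceil t/\eta\rceil+4$. Since $d\geq3$, subspaces of dimension at most two meet the unit sphere in null sets. By compactness there are $\vartheta\in(0,1)$ and finitely many smooth functions $b_i:S^{d-1}\to[0,1]$, each of integral at most $\eta$, with the following property. Given any $M_0$ subspaces of dimension at most two, some $b_i$ equals $1$ on all directions within angle $\vartheta$ of them. We regard $b_i$ as a function of $p/|p|$.

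Let $\cG_0$ be the set of states with $\mu=0$ and $z^1,z^2\in\operatorname{supp}a_0$ for which the lines $X^l+\RR p^l$ are at distance at least $\kappa_0$. Again because $d\geq3$, we can choose $\kappa_0>0$ so that $\cG_0$ has mass at least $1-\eta$ under $\Psi_0$. Finally, divide $[\eta\tau,(1-\eta)\tau]$ into $m$ equal intervals $I_1,\ldots,I_m$, where $m>10/(\eta\sin\vartheta)$ is fixed.

A {\em history} is a sequence of steps, each a move of the appropriate particle, starting in $\cG_0$. Its {\em lines} are the lines $X^l+\RR p^l$ at the beginning and end of its steps. A step starting at position $X$ is a {\em collision} if
\begin{enumerate}
\item[(a)] the last $\lceil\eta/\tau\rceil$ steps of this particle, as far as they exist, were free;
\item[(b)] the step consists of a free move, an arbitrary move during one of the intervals $I_i$, and another free move;
\item[(c)] the new momentum makes an angle at least $\vartheta$ with the linear span of $\ell-X$, for every line $\ell$ of the history so far.
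\end{enumerate}
A history is {\em regular} if each step is free or a collision. It then has at most $M_0$ lines. Let $\cG_j$ be the set of final states of regular histories with $j$ steps.

\begin{lem}\label{lem:geo}
Let $\tau$ be small. In a regular history the curves of the two particles are disjoint. If $\gamma:[0,s+\tau]\to\RR^d$ is the curve of the particle which moved last, and $\delta=\eta\tau/2$, then the sets
\[
\gamma([0,s]),\qquad\gamma((s,s+\delta)),\qquad\gamma([s+\delta,s+\tau])
\]
are pairwise disjoint.
\end{lem}

\begin{proof}
Call two lines adjacent if a collision leads from one to the other. We claim that non-adjacent lines are at a distance bounded below independently of $\tau$. Argue by induction over the collisions, and consider one starting at $X$. The distance from $X$ to each line $\ell$ other than the current one is bounded below. For the preceding line of the same particle this follows from (a) and from (c) at the previous collision. For the others it follows from the induction hypothesis. The new line passes within $v_+\tau$ of $X$. Projecting along $\ell$ and using (c), we see that its distance from $\ell$ is at least $\operatorname{dist}(X,\ell)\sin\vartheta-v_+\tau$. As there are at most $M_0$ lines, the claim follows.

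A curve of speed $v$ consists of pieces of its lines, connected by joints of diameter at most $v\tau/m$. So the two curves are disjoint.

The last step stays within $v\tau$ of $X=\gamma(s)$. The only earlier parts of $\gamma$ that can come this close are the current line behind $X$, the preceding line, and the joint between them. Suppose the step is free. That joint ends at least $v\eta\tau$ behind $X$. So the new segment keeps a distance at least $v\eta\tau\sin\vartheta-v\tau/m>0$ from the joint and from the preceding line.

Suppose the step is a collision. By (a), only the current line is close to $X$. The new joint begins on this line at least $v\eta\tau$ ahead of $X$. By (c), the joint and the outgoing segment can meet the line only within $2v\tau/(m\sin\vartheta)<v\delta$ of that point. This proves the lemma.
\end{proof}

Let $\nu_j$ be the restriction of the law of $\Psi_j$ to $\cG_j$, and let $\Pi_j$ be the indicator function of $\cG_j$. For the step from $j$ to $j+1$, the bracket $\la\,\cdot\,\ra_F$ refers to $\Psi_j$.

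\begin{prop}\label{prop:deco}
A state $\omega\in\cG_{j+1}$ determines the preceding state $\pi(\omega)\in\cG_j$ of any regular history leading to it. For all bounded real Borel functions $F,b$ of the state,
\begin{equation}\label{deco}
\int(F\circ\pi)\,b\,d\nu_{j+1}=\la U^*\Pi_{j+1}b\,U\ra_F .
\end{equation}
\end{prop}

\begin{proof}
Take a regular history leading to $\omega$, and let $\gamma,s,\delta$ be as in Lemma \ref{lem:geo}. Consider any other way of reaching $\omega$ from a state with $\mu=0$ by moves of the same durations. The support of $\mu$ is the union of the curves of positive duration. The two regular curves are disjoint, and the endpoints and speeds are prescribed by $\omega$. So the competing curve $\gamma'$ of the moving particle is $v$-Lipschitz, with $v$ the speed of $\gamma$, and has the same occupation measure and endpoint as $\gamma$.

In particular $\gamma'$ visits the first of the three sets in Lemma \ref{lem:geo}, and ends in the third. It must therefore traverse the middle one, a straight segment of length $v\delta$. This takes time at least $\delta$, which is the total time $\gamma'$ spends there. Hence $\gamma'$ crosses the segment once, at full speed, and never enters it otherwise. It lies in the first set before the crossing and in the third set afterwards. The first set has mass $s$, so the crossing begins at time $s$. We conclude that $\gamma'=\gamma$ on $[s,s+\delta]$, and that both curves have the same occupation measure up to each of these times.

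Thus the values $\mu_u(\omega)$ and $X_u(\omega)$ of $\mu$ and $X$ at time $u\in[0,\delta]$ of the last step are the same for all competitors. In particular $\pi$ is well defined. The regular histories form a compact set, so $\cG_{j+1}$ is compact and $\pi$ is continuous.

Let $\cR$ be the indicator function of the states that can be reached from $\mu=0$ by $j$ arbitrary steps. Then $\cR\Psi_j=\Psi_j$ by Lemma \ref{lem:move}. Put $B=\Pi_{j+1}U\cR$. If $f(\mu,X)$ is an indicator function, then by Lemma \ref{lem:move} the range of $\Pi_{j+1}U(\tau-u)fU(u)\cR$ is carried by the states with $f(\mu_u,X_u)=1$. Applying this to $f$ and $1-f$ gives
\[
\Pi_{j+1}U\cdot U(-u)f(\mu,X)U(u)\,\cR=f(\mu_u,X_u)\,B\qquad(0\leq u\leq\delta).
\]
This extends to all bounded Borel $f$. At $u=0$ it shows that $B$ intertwines $\mu$ and $X$ with their values at $\pi(\omega)$. Take $f=e^{i\xi\cdot X}$ and differentiate at $u=0$, using \eqref{heis} and the fact that the step begins with a free move. This gives the same for $p$. The coordinates of the other particle commute with $B$.

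Hence $BF=(F\circ\pi)B$ for all $F$. It follows that $B^*bB$ commutes with all functions of the state, and so
\[
B^*bB=\EE(B^*bB)=\cR\,\EE(U^*\Pi_{j+1}b\,U)\,\cR .
\]
Multiply by $F$ and take the expectation in $\Psi_j$.
\end{proof}

By \eqref{deco} we have $\pi_*\nu_{j+1}\leq\nu_j$. The mass lost in one step is
\[
\lambda_j=\nu_j(\cG_j)-\nu_{j+1}(\cG_{j+1})=\la U^*(1-\Pi_{j+1})U\ra_{\Pi_j}.
\]

\begin{prop}\label{prop:loss}
Uniformly in $j$ we have $\lambda_j\ll\eta\tau+o(\tau)$ as $\tau\to0$, with an implied constant independent of $\eta$.
\end{prop}

\begin{proof}
Write $U=U_0+U_0C$. A free step preserves regularity, so $(1-\Pi_{j+1})U_0\Pi_j=0$. Similarly, the range of $U_0\Pi_j$ gives no mass to the states of $\cG_{j+1}$ whose last step is a collision. By \eqref{deco} these states therefore have mass at most $\la C^*C\ra_1\ll\tau$.

Let $F$ be the indicator function of the states in $\cG_j$ for which (a) fails in the next step. By the preceding bound, $\int F\,d\nu_j\ll\eta$. By \eqref{gain}, these states contribute to $\lambda_j$ at most
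\[
\la C^*C\ra_F\ll\eta\tau+o(\tau).
\]

Divide the remaining states of $\cG_j$ into Borel classes, with indicator functions $F_i$, such that in class $i$ we have $b_i=1$ on all directions forbidden by (c). Let $E_i$ be the indicator function of $\{b_i=1\}$. By Lemma \ref{lem:move} and the definition of $C_I$, the range of $U_0(1-E_i)C_{I_k}F_i$ is carried by states obtained from $\cG_j$ by a collision. Hence
\[
(1-\Pi_{j+1})UF_i=(1-\Pi_{j+1})U_0\big(E_iC+(1-E_i)D\big)F_i,\qquad D=C-\sum_{k=1}^mC_{I_k}.
\]
So these classes contribute at most $2\sum_i\la C^*b_iC\ra_{F_i}+2\la D^*D\ra_1$. Since $\cK b_i\ll\eta$, the sum is $\ll\eta\tau+o(\tau)$ by \eqref{gain}.

Finally, expand $1+C$ as a time-ordered product over the $m+2$ intervals. Then $D$ is $C_{[0,\eta\tau]}+C_{[(1-\eta)\tau,\tau]}$ plus finitely many products of two or more factors $C_I$. By \eqref{apriori}, Lemma \ref{lem:double} and $\|A\|_2^2\leq\|A\|\,\|A\|_1$, we have
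\[
\limsup_{r\to0}\sup_\Phi\|D\Lambda\|_2^2\ll\eta\tau+o(\tau).
\]
By \eqref{dom} the same bound holds for $\la D^*D\ra_1$.
\end{proof}

\section{The Boltzmann-Grad limit}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{general}]
By Proposition \ref{prop:loss}, as $\tau\to0$, every $\nu_j$ with $j\leq2N$ has mass $1-O(\eta)-o(1)$.

Consider either of the two stages, and let $F$ be a real, bounded, continuous function of the particle which does not move. For $0\leq s\leq t$, let $f_s$ be the law of the moving particle after it has moved for time $s$, weighted by $F$. This finite measure does not depend on $\eta$ or $\tau$, and is weakly continuous in $s$. For real $b\in C_c^\infty$, equations \eqref{deco} and \eqref{gen} give
\[
\int Fb\,d\nu_{j+1}=\int F\,(b+\tau\cA b)\,d\nu_j+O(\lambda_j)+o(\tau).
\]
Sum over the steps up to time $s$, let $\tau\to0$, and then let $\eta\to0$. We obtain
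\[
\int b\,df_s=\int b\,df_0+\int_0^s\!\!\int\cA b\,df_u\,du .
\]
Thus $f_s$ is a weak solution of \eqref{LB}. The collision operator is bounded on measures supported in $v_-\leq|p|\leq v_+$. Duhamel's formula and Gronwall's inequality therefore show that this solution is unique.

Applied to the first stage with $F=1$, this shows that $z^1$ has density $L(t)a$ under $\Psi_N$. Under $\Psi_N$ the variable $z^2$ is independent of $z^1$ with density $a$, since the second tensor factor does not depend on $\Phi$. The second stage then shows that $(z^1,z^2)$ has density $L(t)a\otimes L(t)a$ under $\Psi_{2N}$.

Now consider the real random variable
\[
Y_r=\tr\big[U(t)\Op(a_0)^2U(t)^{-1}\Op(b)\big],
\]
and put $y=\int(L(t)a)\,b$. Along the ultrafilter,
\[
\mathbf EY_r\to\la\Psi_{2N},b(z^1)\Psi_{2N}\ra=y,\qquad\mathbf EY_r^2\to\la\Psi_{2N},b(z^1)b(z^2)\Psi_{2N}\ra=y^2 .
\]
The sequence $r\to0$ and the ultrafilter were arbitrary. Hence $\mathbf E(Y_r-y)^2\to0$. By the reductions of Section \ref{sec:weyl}, this proves \eqref{limit}.
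\end{proof}

\end{document}
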